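# UNIFORMIZATION AND STABILITY IN QUATERNIONIC AND CAYLEY HYPERBOLIC GEOMETRY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed manifold modeled on the sphere at infinity of a quaternionic hyperbolic space of dimension $n\ge2$, or of the Cayley hyperbolic plane, is Kleinian. Its holonomy group is discrete and geometrically finite, and the manifold is the quotient of the discontinuity set of this group. Nothing is assumed about curvature, holonomy or topology. The statement fails in real and in complex hyperbolic geometry. As a consequence, discreteness and convex cocompactness survive arbitrarily large deformations of the structure at infinity.

*Mathematics Subject Classification.* 57M50, 22E40, 53C26, 32V05, 35N05.

## 1. Introduction and formulation of main results

This paper relates noncompact locally symmetric spaces of rank one to the geometric structures at their infinity. Let $X=\mathbb H^n_{\mathbb K}$ be the hyperbolic space over $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$, and let $G$ be the identity component of its isometry group. A *spherical manifold* is a manifold $N$ with charts in $\partial X$ and transition maps in $G$. According to $\mathbb K$, these are the conformally flat, spherical CR, spherical quaternionic contact and spherical octonionic contact manifolds [Bi].

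Such a manifold has a developing map $\widetilde N\to\partial X$ and a holonomy group $\Gamma\subset G$. We call it *Kleinian* if $\Gamma$ is discrete and the developing map identifies $N$ with $\Omega(\Gamma)/\Gamma$, where $\Omega(\Gamma)$ is the discontinuity set. Then $N$ is the boundary at infinity of $M=X/\Gamma$.

Apanasov [Ap] studies the deformation spaces of $M$ and $N$ side by side. He contrasts their flexibility over $\mathbb R$ and $\mathbb C$ with the rigidity over $\mathbb H$ and $\mathbb O$ found by Pansu [P] and Corlette [Co2]. Comparing the two spaces leads to a classical question.

**Problem.** *Which closed spherical manifolds are Kleinian? If the structure at infinity of $M$ is deformed, does the holonomy group remain discrete?*

Over $\mathbb R$, bending through large angles produces non-discrete holonomy, cf. [JM]. Over $\mathbb C$, a cocompact lattice in $SU(n-1,1)$ has a circle bundle at infinity, and finite covers that unwrap the fiber are not Kleinian. Such covers exist in every dimension, see [BS, ST].

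The positive results therefore carry extra hypotheses. Schoen and Yau [SY] and Cheng, Chiu and Yang [CCY] assume positive scalar curvature. Nemirovski and Shafikov [NS] assume that $N$ bounds a Stein manifold. Quaternionic structures were studied under restrictions on their holonomy or automorphisms by Kamishima [Ka], and in connection with the Yamabe invariant by Shi and Wang [SW].

We show that over $\mathbb H$ and $\mathbb O$ no hypothesis is needed. **From now on, $\mathbb K=\mathbb H$ and $n\ge2$, or $\mathbb K=\mathbb O$ and $n=2$.**

**Theorem 6.2.** *Every closed connected spherical manifold is Kleinian. Its holonomy group is geometrically finite, and all its cusps have maximal rank.*

This follows from a filling theorem. A *convex end* is a complete manifold $E\cong S\times[0,\infty)$ of infinite volume, locally isometric to $X$, whose boundary $S$ is closed, connected and strictly convex with respect to the normal pointing into $E$. For example, the exterior normal rays of a closed strictly convex hypersurface in any manifold locally isometric to $X$ sweep out such an end.

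**Theorem 6.1.** *The holonomy group $\Gamma$ of a convex end $E$ is discrete, and $E$ embeds isometrically in $X/\Gamma$ with complement of finite volume.*

The second part of the Problem is answered by a global form of stability.

**Corollary 6.3.** *Let $N$ be a closed connected manifold, and let $R$ be the intersection of all finite index subgroups of $\pi_1N$. The holonomy of every spherical structure on $N$ is a discrete faithful representation of the same group $\pi_1N/R$. If one of these representations is convex cocompact, then all of them are.*

We also obtain topological obstructions. For instance, tori and closed locally symmetric spaces of noncompact type carry no such structure:

**Corollary 6.4.** *A closed aspherical spherical manifold with residually finite fundamental group is an infranilmanifold.*

The proof fills $E$ by analytic continuation, in the spirit of Rossi's theorem [Ro]. Holomorphic functions are replaced by the pluriharmonic functions of Baston [Ba] and Alesker [Al1, Al2]. These do not form an algebra, so the complex-analytic construction of the filling is not available.

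In §3 we produce many pluriharmonic functions near $S$. We use the bumps of Andreotti and Grauert [AG] and the peak functions of Boutet de Monvel [BM]. In §4 we continue these functions as far as possible, and prove an analogue of Oka's lemma for the resulting incomplete orbifold.

The main estimate is in §5. It shows that neighborhoods of the boundary of this orbifold have capacity decaying like a power of their size. It is a weighted version of the Bochner formula behind Corlette's theorems [Co1, Co2]; a Kähler ancestor is [GR]. In §6 this decay shows that generic discs miss the boundary, so the continuation has no monodromy.

## 2. Hyperbolic geometry and pluriharmonic functions

Put $k=\dim_{\mathbb R}\mathbb K$, $\lambda=k(k-2)$ and $c=(n-1)\lambda$. We realize $X$, with curvature in $[-4,-1]$, as the unit ball in $\mathbb K^n=\mathbb R^{kn}$. The following facts are classical, see [Mo, §19].

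Each vector $v\ne0$ lies in a unique *$\mathbb K$-line* $\mathbb Kv$, a real subspace of dimension $k$. The space $(\mathbb Kv)^\perp$ is an orthogonal sum of $n-1$ such lines. Another $\mathbb K$-line projects to $\mathbb Kv$ by a similarity of some ratio $\cos\alpha$, and onto a $\mathbb K$-line in $(\mathbb Kv)^\perp$ by a similarity of ratio $\sin\alpha$. The function $q(v,w)=|v|^2|\mathrm{pr}_{\mathbb Kv}w|^2$ is symmetric and quadratic in each variable, and

$$\sinh^2\operatorname{dist}(x,y)=\frac{\Psi(x,y)}{(1-|x|^2)(1-|y|^2)},\qquad \Psi(x,y)=|x-y|^2-|x|^2|y|^2+q(x,y).\tag{2.1}$$

The stabilizer of $0$ acts linearly. Translates of $\mathbb K$-lines meet $X$ in totally geodesic subspaces of curvature $-4$, which are permuted by $G$. Each has a metric proportional to $(1-|x|^2)^{-2}|dx|^2$. Their tangent spaces form a parallel family, which we also call $\mathbb K$-lines.

A *$\mathbb K$-hyperbolic* orbifold is one modeled on $(G,X)$, not necessarily complete. Its universal cover is a manifold with a developing map to $X$. A chart is *centered* at the point that it sends to $0$.

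For a symmetric 2-tensor $\beta$, define $\beta^\sharp$ and $T[\beta]$ by

$$\beta^\sharp(v,v)=|v|^2\operatorname{tr}_{\mathbb Kv}\beta,\qquad T[\beta]=(\operatorname{tr}\beta)\,g-\beta^\sharp ,$$

where $g$ is the metric. Then

$$T[v\otimes v]=|v|^2\,\mathrm{pr}_{(\mathbb Kv)^\perp},\qquad \langle\beta^\sharp,\beta\rangle=\tfrac1k|\beta^\sharp|^2 .\tag{2.2}$$

The polarized form of the second identity is checked on the tensors $v\otimes v$.

Set
$$Pu=(\operatorname{Hess}u)^\sharp+\lambda u\,g .$$
Along each totally geodesic $\mathbb K$-line this is the conformal Laplacian. We call $u$ *pluriharmonic* if $Pu=0$. A continuous real function is *plurisubharmonic* if it is a subsolution of the conformal Laplacian on each such line. For smooth $u$ this means $Pu\ge0$.

In a chart, write $u=mv$ with $m(x)=(1-|x|^2)^{(k-2)/2}$. By conformal covariance, $u$ is pluriharmonic exactly when $\Delta_Lv=0$ for all $\mathbb K$-lines $L$, where $\Delta_L$ is the Euclidean Laplacian along $L$. Such a $v$ is harmonic, hence real-analytic. Likewise $u$ is plurisubharmonic exactly when $v$ is subharmonic on all translates of $\mathbb K$-lines.

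**Lemma 2.1.** *The symbols of the operators $\Delta_L$ have common zero set*
$$Z=\{\xi+i\eta:\ \eta\in\mathbb K\xi,\ |\eta|=|\xi|,\ \eta\perp\xi\}\subset\mathbb C^{kn}.$$
*Its complex codimension is $k(n-1)/2+1\ge3$.*

*Proof.* The symbol of $\Delta_L$ vanishes at $\xi+i\eta$ when the projections of $\xi$ and $\eta$ to $L$ are orthogonal and have equal length. Lines in $(\mathbb K\xi)^\perp$ force $\eta\in\mathbb K\xi$, and the line $\mathbb K\xi$ gives the other two conditions. The converse holds because projections between lines are similarities. Thus $\dim_{\mathbb R}Z=kn+k-2$. $\square$

**Lemma 2.2.** *Let $h$ be harmonic and $w$ smooth. The vector field $Y=w\,T[\operatorname{Hess}h]\nabla h+T[dh\otimes dh]\nabla w$ satisfies*
$$\operatorname{div}Y=|\nabla h|^2\operatorname{tr}_{(\mathbb K\nabla h)^\perp}\operatorname{Hess}w-w\Big(\tfrac1k\big|T[\operatorname{Hess}h]\big|^2+c\,|\nabla h|^2\Big).$$

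*Proof.* The operation $T$ is parallel, and $T[e\otimes e]e=0$ by (2.2). Differentiating in $e$ gives $T[e\otimes v+v\otimes e]e=-T[e\otimes e]v$. Summing over an eigenbasis of $\operatorname{Hess}h$, we get
$$\operatorname{div}T[dh\otimes dh]=-T[\operatorname{Hess}h]\nabla h .$$

The identity $T[e\otimes e]e=0$ also shows that the symmetric part of $\nabla^3f$ does not contribute to $\operatorname{div}T[\operatorname{Hess}f]$. So at each point this divergence is a linear function of $df$. If $f$ is pluriharmonic, then $T[\operatorname{Hess}f]=-cf\,g$. The pluriharmonic functions $m\cdot(\text{linear})$ have arbitrary differential at the center of a chart. Hence
$$\operatorname{div}T[\operatorname{Hess}f]=-c\,df\quad\text{for all }f.$$

Finally, $\langle T[\operatorname{Hess}h],\operatorname{Hess}h\rangle=-\frac1k|T[\operatorname{Hess}h]|^2$ by (2.2), since $\Delta h=0$. Now expand $\operatorname{div}Y$; the two mixed terms cancel. $\square$

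## 3. Pluriharmonic functions near a convex hypersurface

Let $E$ be a convex end, and extend it slightly across $S$. Choose a defining function $\rho$ of $S$ that is positive inside $E$ and has positive definite Hessian near $S$. Put $W_\varepsilon=\{|\rho|<\varepsilon\}$.

The metric of $X$ is Euclidean to first order at $0$. So there are $s_0,a_0>0$ such that, in the chart centered at any point near $S$, the Euclidean Hessian of $\rho$ is at least $2a_0$ on the ball $|y|<s_0$.

**Proposition 3.1.** *For small $\varepsilon$, the complex-valued pluriharmonic functions on $W_\varepsilon$ separate its points.*

Let $I$ be the ideal generated by the symbols of the $\Delta_L$ in the polynomial ring $\mathcal R$. A free resolution of $\mathcal R/I$ gives a complex of constant coefficient operators $P_0,P_1,P_2$. The components of $P_0$ form a basis of the span of the $\Delta_L$. By Lemma 2.1, $I$ has height at least three, so $\operatorname{Ext}^2_{\mathcal R}(\mathcal R/I,\mathcal R)=0$.

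We use the following consequences of the theorems of Ehrenpreis, Malgrange and Palamodov [Ma; Pa; H, Ch. VII]. Let $O$ be convex and open.

* **(a)** If $P_1f=0$ on $O$, then $f=P_0u$ on $O$. This holds for smooth functions and for distributions.
* **(b)** If $f\in\mathcal E'(O)$ and $P_2f=0$, then $f\in P_1\mathcal E'(O)$.
* **(c)** $\mathcal E'(O)\cap P_2\mathcal E'(\mathbb R^{kn})=P_2\mathcal E'(O)$.

Here (a) is injectivity of $C^\infty(O)$ and $\mathcal D'(O)$ over $\mathcal R$. Statement (b) is flatness of $\mathcal E'(O)$ combined with $\operatorname{Ext}^2=0$. Statement (c) is dual to the facts that the transpose of $P_2$ has closed range on $C^\infty(O)$, and that its entire solutions are dense among its solutions on $O$.

**Lemma 3.2.** *Let $O\subset D$ be convex open sets, $\ell$ a linear function and $\sigma>0$. Assume that $O\cap\{\ell\ge-2\sigma\}$ is relatively compact in $D$, and put $D'=D\cap\{\ell>-\sigma/2\}$. If $f$ is smooth and $P_1f=0$ near $D\setminus O$, then $f=P_0u$ near $D'\setminus O$, with $u$ smooth.*

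*Proof.* Take $\tilde f$ smooth on $D$ and equal to $f$ near $D\setminus O$, and put $f_2=P_1\tilde f$. Let $\chi=\chi(\ell)$ be a cutoff equal to $1$ for $\ell\ge-\sigma$ and to $0$ for $\ell\le-2\sigma$. Then $\chi f_2$ has compact support in $O$, and $P_2(\chi f_2)$ has compact support in $O'=O\cap\{\ell<-\sigma/2\}$.

By (c), $P_2(\chi f_2)=P_2f_2'$ with $f_2'\in\mathcal E'(O')$. By (b), $\chi f_2-f_2'=P_1f_1$ with $f_1\in\mathcal E'(O)$. So $P_1(\tilde f-f_1)=0$ on $D'$, and (a) gives $\tilde f-f_1=P_0u$ there. Near $D'\setminus O$ this reads $P_0u=f$. There $\Delta u$ is smooth, so $u$ is smooth. $\square$

For an open set $U$, let $\mathcal Z(U)$ consist of the smooth tensors that are locally of the form $Pu$. In a chart, $P(mv)$ is the image of $P_0v$ under a smooth injective bundle map. By (a), $\mathcal Z$ then corresponds locally to $\ker P_1$. In particular, $\mathcal Z(U)$ is a Fréchet space. We call tensors of the form $Pu$ *exact*.

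**Lemma 3.3.** *For small $\varepsilon$ there is $\varepsilon'\in(\varepsilon,2\varepsilon)$ with the following property. If $f_j\to0$ in $\mathcal Z(W_{\varepsilon'})$ and each $f_j$ is exact on $W_\varepsilon$, then $f_j=Pv_j$ on $W_\varepsilon$ with $v_j\to0$ in $C^\infty(W_\varepsilon)$.*

*Proof.* Put $A_0=\overline{W}_\varepsilon$. At each point of $\partial A_0$ take a small ball $D$ in a centered chart, meeting only one component of $\partial A_0$.

At a point of $\{\rho=\varepsilon\}$, the set $A_0\cap D$ is convex; let $D'$ be a smaller concentric ball. At a point of $\{\rho=-\varepsilon\}$, the set $O=D\setminus A_0$ is convex. By strict convexity, Lemma 3.2 applies with $\ell=d\rho(0)$ and $\sigma$ small, and gives a neighborhood $D'$.

Choose functions $\beta_1,\dots,\beta_p\ge0$, each supported in one of these sets $D'$, whose sum is positive on $\partial A_0$. Put
$$A_j=\{|\rho|\le\varepsilon+\delta(\beta_1+\dots+\beta_j)\}.$$
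For small $\delta>0$, the convexity properties above hold for every $A_j$.

Let $f$ be a section of $\mathcal Z$ near $A_{j-1}$. By (a) or Lemma 3.2, $f=Pu$ near $A_{j-1}\cap D'$, where $D'\supset\operatorname{supp}\beta_j$. Take $\chi\in C_c^\infty(D')$ equal to $1$ near $\operatorname{supp}\beta_j$. Then $f-P(\chi u)$ extends by zero to a neighborhood of $A_j$. After $p$ steps, every section of $\mathcal Z$ near $A_0$ agrees on $W_\varepsilon$, modulo an exact tensor, with a section $f'$ defined near $A_p$.

Choose $\varepsilon'\in(\varepsilon,2\varepsilon)$ with $\overline W_{\varepsilon'}\subset\operatorname{int}A_p$. Cover $\overline W_{\varepsilon'}$ by finitely many coordinate balls $U_i\subset A_p$. Take $\chi_i\in C_c^\infty(U_i)$ with sum $1$ near $\overline W_{\varepsilon'}$.

Let $\mathcal C$ be the Fréchet space of cocycles $z=(u_{ij})$ of pluriharmonic functions on the sets $U_i\cap U_j$. The tensors $P(\sum_j\chi_ju_{ij})$ on $U_i$ glue to an element $\kappa(z)\in\mathcal Z(W_{\varepsilon'})$. The operator $\kappa$ is compact by interior estimates for harmonic functions. By (a), $f'=Pu_i$ on $U_i$, and then $f'-P(\sum\chi_ju_j)=\kappa\big((u_i-u_j)\big)$.

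Consequently the Fréchet space
$$\{(f,z,u)\in\mathcal Z(W_{\varepsilon'})\times\mathcal C\times C^\infty(W_\varepsilon):\ f-\kappa(z)=Pu\text{ on }W_\varepsilon\}$$
projects onto $\mathcal Z(W_{\varepsilon'})$. A compact perturbation of a surjection of Fréchet spaces has closed range of finite codimension [S]. Apply this to $(f,z,u)\mapsto f-\kappa(z)$. Its range consists of tensors that are exact on $W_\varepsilon$, so the space of all such tensors is closed. The open mapping theorem finishes the proof. $\square$

*Proof of Proposition 3.1.* Assume $4\varepsilon<a_0s_0^2/4$. Let $x\ne x'$ be points of $W_\varepsilon$ with $\rho(x')\le\rho(x)$, and use a chart centered at $x$. By Lemma 2.1 there is $\zeta\in Z$ with real part $\xi=\nabla\rho(0)$. The functions $e_j(y)=m(y)e^{j\zeta\cdot y}$ are pluriharmonic, and
$$\xi\cdot y\le\rho(y)-\rho(x)-a_0|y|^2 .$$

Let $\chi$ be supported in $|y|<s_0$ and equal to $1$ for $|y|\le s_0/2$. Then $P(\chi e_j)\to0$ in $\mathcal Z(W_{\varepsilon'})$. By Lemma 3.3 there are $v_j\to0$ such that $\chi e_j-v_j$ is pluriharmonic on $W_\varepsilon$. These functions tend to $1$ at $x$ and to $0$ at $x'$. $\square$

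## 4. The envelope of a convex end

Fix $W=W_\varepsilon$ as in Proposition 3.1. Let $\mathcal H$ be the space of pluriharmonic functions on $W$, and let $\Gamma$ be the holonomy group of $E$. At this stage $\Gamma$ need not be discrete in $G$.

Consider families of pluriharmonic functions, indexed by $\mathcal H$ and defined on a common open subset of $X$. Their germs form an étalé space over $X$, which is Hausdorff by analyticity, and on which $G$ acts. The functions of $\mathcal H$, read in the developing charts, map $\widetilde W$ into this space. Let $\Sigma$ be the component containing the image. It is a manifold with a local isometry to $X$, and $\Gamma$ acts on it by isometries.

Evaluation $\Sigma\to\mathbb C^{\mathcal H}$ is $\Gamma$-invariant, and it is injective on $W$ by Proposition 3.1. So an element of $\Gamma$ that moves a point of the image of $\widetilde W$ sufficiently little fixes a neighborhood of that point, and is trivial. Hence $\Gamma$ is discrete in $\operatorname{Isom}\Sigma$. The quotient $V=\Sigma/\Gamma$ is a $\mathbb K$-hyperbolic orbifold in which $W$ embeds.

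For $y\in\Sigma$, let $r(y)$ be the largest radius of a ball in $X$ that lifts to $\Sigma$ with center $y$. Either $r\equiv\infty$, or $r$ is finite and 1-Lipschitz. The function
$$\varphi=(\sinh r)^{-(k-2)}$$
descends to $V$. To study it we need a form of Levi's extension theorem, which we prove by the method of Cartan and Thullen.

**Lemma 4.1.** *Let $\vartheta$ be a $C^2$ function near $x_0\in\mathbb R^{kn}$, with $\vartheta(x_0)=0$ and $d\vartheta(x_0)\ne0$. Suppose that $\Delta_L\vartheta(x_0)<0$ for some $\mathbb K$-line $L\subset\ker d\vartheta(x_0)$. Then there is $\sigma>0$ with the following property. For every solution $v$ of $P_0v=0$ on $\{\vartheta<0\}$, and every point $x_1$ close to $x_0$ on the inner normal, the Taylor series of $v$ at $x_1$ converges on the ball of radius $\sigma$.*

*Proof.* Put $\vartheta_1=\vartheta+\eta|x-x_0|^2$. If $\eta$ and $s$ are small, then at each point of the ball $B=\{|x-x_0|\le s\}$ we have $d\vartheta_1\ne0$, and $\Delta_{L'}\vartheta_1<0$ for some $\mathbb K$-line $L'\subset\ker d\vartheta_1$.

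Let $v$ be real, and let $\delta,\delta'>0$. The function $f=v+\delta'|x|^2$ has $\Delta_{L'}f>0$ for all $L'$. So its maximum on $B\cap\{\vartheta_1\le-\delta\}$ is not attained in the interior. Nor is it attained on $\{\vartheta_1=-\delta\}\cap\operatorname{int}B$. Indeed, there we would have $df=\mu\,d\vartheta_1$ with $\mu\ge0$, and $\Delta_{L'}f\le\mu\Delta_{L'}\vartheta_1\le0$.

Hence the maximum is attained on $\partial B$, and thus in the compact set $A=B\cap\{\vartheta\le-\eta s^2\}$. Apply this to all derivatives of $\pm v$, and let $\delta,\delta'\to0$. We obtain
$$|\partial^\alpha v|\le\max_A|\partial^\alpha v|\quad\text{on }B\cap\{\vartheta_1<0\}.$$
The Cauchy estimates for harmonic functions on $A$ give a radius of convergence independent of $v$ and $x_1$. $\square$

**Proposition 4.2.** *The function $\varphi$ is plurisubharmonic.*

*Proof.* We may assume that $r$ is finite. Use a chart centered at a given point of $\Sigma$, and put $Q(y)=(1-|y|^2)\sinh^2r(y)$, so that $\varphi=m\,Q^{-(k-2)/2}$. Let $L'$ be a $\mathbb K$-line. Let $Q_1$ be a $C^2$ function near $0$ in $L'$, with $Q_1\le Q$ and $Q_1(0)=Q(0)$. We must show that $Q_1^{-(k-2)/2}$ has nonnegative Laplacian at $0$, that is,
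$$\Delta_{L'}Q_1\le\frac k2\,\frac{|\nabla Q_1|^2}{Q_1}\quad\text{at }0.\tag{4.1}$$

The lift of the ball $\{|x|<b\}$, where $b=\tanh r(0)$, fails to extend across some boundary point $x_0$. The lifts of the balls of radius $r(y)$ about points $y$ near $0$ agree on their intersections, which are convex and contain $0$. So the union $\mathcal W$ of these balls lifts, and $x_0\notin\mathcal W$. By (2.1),
$$\Psi(x_0,y)\ge(1-b^2)Q_1(y)\quad\text{for }y\in L'\text{ near }0,\tag{4.2}$$
with equality at $0$. Thus $(1-b^2)Q_1(0)=b^2$ and $(1-b^2)\,dQ_1(0)y=-2x_0\cdot y$. If $\alpha$ is the angle between $L'$ and $\mathbb Kx_0$, then (4.1) becomes
$$(1-b^2)\,\Delta_{L'}Q_1(0)\le2k\cos^2\alpha .\tag{4.3}$$

For $\alpha=0$ this follows from (4.2), since then $\Psi(x_0,y)=|x_0-y|^2$.

For $\alpha>0$, let $L$ be the projection of $L'$ to $(\mathbb Kx_0)^\perp$. Let $y(x)\in L'$ be the vector whose projection to $L$ is $(1-b^2)^{-1}\mathrm{pr}_Lx$. For $x$ near $x_0$, put
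$$\vartheta(x)=\Psi(x,y(x))-(1-|x|^2)\,Q_1(y(x)).$$
Then $\{\vartheta<0\}\subset\mathcal W$, $\vartheta(x_0)=0$ and $\nabla\vartheta(x_0)=2x_0/(1-b^2)$.

Let $x=x_0+w$ with $w\in L$, and write $y=y(x)$. Then $|w|=(1-b^2)|y|\sin\alpha$. Up to terms $o(|w|^2)$,
$$\begin{aligned}\Psi(x,y)&=b^2-2x_0\cdot y+\Big(1-\frac2{1-b^2}\Big)|w|^2+(1-b^2\sin^2\alpha)|y|^2,\\ (1-|x|^2)Q_1(y)&=b^2-2x_0\cdot y-\frac{b^2}{1-b^2}|w|^2+\frac{1-b^2}2\operatorname{Hess}Q_1(y,y).\end{aligned}$$
Subtracting, we find
$$\vartheta(x_0+w)=|y|^2\cos^2\alpha-\frac{1-b^2}2\operatorname{Hess}Q_1(y,y)+o(|w|^2).$$

The map $w\mapsto y$ is a similarity. So if (4.3) fails, then $\Delta_L\vartheta(x_0)<0$. By Lemma 4.1, all functions of our family then extend to one ball containing $x_0$. The extensions agree with the given functions on the convex intersection of this ball with $\{|x|<b\}$. This contradicts the choice of $x_0$. $\square$

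**Corollary 4.3.** *There is a smooth function $\psi$ on $V$ with $\varphi<\psi<\varphi+2$ and $P\psi\ge0$. Every set $\{\psi\le t\}$ is complete, and $|\nabla\psi|$ is bounded on it.*

*Proof.* We apply Richberg's regularization [De, Ch. I, §5.E] to $\varphi+1$, which is strictly plurisubharmonic because $P1=\lambda g$. In small centered charts, mollify $(\varphi+1)/m$ with a radial kernel and multiply by $m$. This preserves strict plurisubharmonicity and invariance under the local groups. Add small invariant bumps, and glue by a regularized maximum $\mathcal M$.

The gluing preserves $P\ge0$. Indeed, $\mathcal M$ is convex and nondecreasing, $\sum\partial_i\mathcal M=1$, and $\mathcal M(u_1,\dots)\ge\max u_i$. The gradient of the result is a convex combination of the local gradients.

On $\{\psi\le t\}$ the radius $r$ is bounded below. This gives completeness and a bound on the local Lipschitz constant of $\varphi$, hence on $|\nabla\psi|$. $\square$

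If $S$ does not separate $V$, replace $V$ by the infinite cyclic cover dual to $S$, choose a lift of $W$, and pull back $r$, $\varphi$ and $\psi$. Let $V^-$ be the closed side of $S$ containing $\{-\varepsilon<\rho\le0\}$. It has strictly convex boundary $S$. The orbifold
$$V^+=V^-\cup_SE$$
is $\mathbb K$-hyperbolic, has no boundary, and has holonomy group $\Gamma$.

## 5. Decay of capacity

In this section $V^-$ is any connected $\mathbb K$-hyperbolic orbifold with compact, connected, strictly convex boundary $S$. The function $\psi>0$ is smooth, $P\psi\ge0$, and each set $\{\psi\le t\}$ is complete with $|\nabla\psi|$ bounded on it.

For $t>\max_S\psi$, define
$$\operatorname{cap}(t)=\inf\int_{V^-}|\nabla u|^2 .$$
The infimum is over compactly supported Lipschitz functions with $u=1$ on $S$ and $u=0$ on $\{\psi\ge t\}$.

**Theorem 5.1.** *We have $\operatorname{cap}(t)=O(t^{-\theta})$ as $t\to\infty$, where $\theta=\log(3/2)/\log5$.*

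*Proof.* Let $t>4\max_S\psi$ be a regular value, and let $D$ be the component of $\{\psi\le t\}$ containing $S$. Let $h$ minimize the energy in the completion of the class of competitors, and take $h=0$ off $D$. Then $h$ is harmonic in $D$ and smooth up to $\partial D$. It satisfies $0\le h\le1$, equals $1$ on $S$, and vanishes on the rest of $\partial D$.

Apply Lemma 2.2 with $w=t-\psi\ge0$. Since $(\mathbb K\nabla h)^\perp$ is a sum of $n-1$ lines and $P\psi\ge0$,
$$\operatorname{div}Y\le c\,(\psi-w)|\nabla h|^2-\tfrac1k\,w\,\big|T[\operatorname{Hess}h]\big|^2 .$$

On $\partial D$ the gradient of $h$ is parallel to the outer normal $\nu$, so $T[dh\otimes dh]\nu=0$. Hence $\langle Y,\nu\rangle=0$ where $\psi=t$. On $S$, with $\mathrm{II}$ the second fundamental form,
$$\langle Y,\nu\rangle=w\,|\nabla h|^2\operatorname{tr}_{(\mathbb K\nu)^\perp}\mathrm{II}\ge0 .$$

Let $\chi$ be a compactly supported Lipschitz function on $D$ with $0\le\chi\le1$. By the divergence theorem and the Cauchy–Schwarz inequality,
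$$0\le\int_D\operatorname{div}(\chi^2Y)\le c\int_D\chi^2(\psi-w)|\nabla h|^2+\int_D\big(kw|\nabla\chi|^2+2|\nabla\chi||\nabla w|\big)|\nabla h|^2 .$$
Since $D$ is complete in its intrinsic metric, we can let $\chi\to1$ with $\sup|\nabla\chi|\to0$. As $c>0$, this gives
$$\int_D(t-2\psi)\,|\nabla h|^2\le0 .\tag{5.1}$$

The factor $t-2\psi$ is at least $t/2$ on $\{\psi<t/4\}$, and at least $-t$ on all of $D$. Therefore
$$\int_{\{\psi<t/4\}}|\nabla h|^2\le\tfrac23\operatorname{cap}(t).$$

Let $u$ be a competitor for $\operatorname{cap}(t/4)$. Then $u-h$ is an admissible variation of $h$, so
$$\operatorname{cap}(t)=\int\langle\nabla h,\nabla u\rangle\le\Big(\tfrac23\operatorname{cap}(t)\Big)^{1/2}\Big(\int|\nabla u|^2\Big)^{1/2}.$$
Thus $\operatorname{cap}(t)\le\frac23\operatorname{cap}(t/4)$. The capacity is nonincreasing in $t$, and by Sard's theorem there are regular values $t_j$ with $4t_j\le t_{j+1}\le5t_j$. The estimate follows. $\square$

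## 6. Uniformization and global stability

**Theorem 6.1.** *The holonomy group $\Gamma$ of a convex end $E$ is discrete, and $E$ embeds isometrically in $X/\Gamma$ with complement of finite volume.*

*Proof.* We first show that the developing map $\operatorname{dev}:\widetilde V^+\to X$ of the orbifold $V^+$ from §4 is injective.

Suppose that $\operatorname{dev}p=\operatorname{dev}p'$ with $p\ne p'$. Join both points to a point $p_0$ over the interior of $E$, and put $o=\operatorname{dev}p_0$. The two developed paths form a loop. Place it on a circle through $0$ in the closed unit disc $\mathbb D$, and extend it to a smooth map $f:\mathbb D\to X$ with $f(0)=o$.

Let $\mathcal U$ be a small neighborhood of the identity in $G$. For $\gamma\in\mathcal U$, the two translated paths still lift, starting near $p_0$, and their lifts have distinct endpoints. So $\gamma f$ does not lift over all of $\mathbb D$.

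Let $R(\gamma)\le1$ be the largest radius such that $\gamma f$ lifts over $|s|<R(\gamma)$, starting near $p_0$. Write $f_\gamma$ for the projection of this lift to $V^+$. There is $R_0>0$ such that every $f_\gamma$ is defined on $|s|\le R_0$ and maps this disc into $E$.

The image of $f_\gamma$ contains points of $V^-$ where $r$ is arbitrarily small. Otherwise $\operatorname{dev}$ would be invertible on balls of a fixed radius about all points of the lift, and the lift would extend.

For large $t$, take a competitor $u_t$ for $\operatorname{cap}(t)$ with energy $O(t^{-\theta})$, and extend it by $1$ to $E$. Put $H=u_t\circ f_\gamma$. The function $u_t$ vanishes where $\varphi\ge t$, and the functions $r$ and $f_\gamma$ are uniformly Lipschitz. So there is a point $s_1$ such that $H=0$ at all points of its domain within distance $\delta=c_1t^{-1/(k-2)}$ of $s_1$. Here $c_1>0$ does not depend on $t$ or $\gamma$.

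The segments from $s_1$ to the disc $|s|\le R_0$, where $H=1$, fill an angle of at least $2R_0$. Along each of them, with $\tau$ the distance from $s_1$,
$$1\le\Big(\int|\nabla H|\,d\tau\Big)^2\le\log(2/\delta)\int|\nabla H|^2\,\tau\,d\tau .$$
Integrating over the angle gives
$$\int_{|s|<R(\gamma)}|\nabla H|^2\ge\frac{c_2}{\log t}\qquad\text{for all }\gamma\in\mathcal U.\tag{6.1}$$

We now average over $\gamma$. Write $f(s)=a(s)o$ with $a:\mathbb D\to G$ smooth and $a(0)=1$. Consider the frame bundle
$$\mathcal F=\pi_1^{\mathrm{orb}}(V^+)\backslash\{(x,\gamma)\in\widetilde V^+\times G:\ \operatorname{dev}x=\gamma o\}.$$
It carries Haar measure, which projects to a multiple of the volume of $V^+$. For small $\mathcal U$, the starting frames embed $\mathcal U$ in $\mathcal F$.

Fix $s$, and send each $\gamma$ with $R(\gamma)>|s|$ to the frame $\gamma a(s)$ over $f_\gamma(s)$. This map is injective, by uniqueness of lifts along the radius $[0,s]$ traversed backwards. It preserves measure, since $G$ is unimodular. By Fubini's theorem,
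$$\int_{\mathcal U}\int_{|s|<R(\gamma)}|\nabla H|^2\le C\int_{V^+}|\nabla u_t|^2=O(t^{-\theta}).$$
For large $t$ this contradicts (6.1). Hence $\operatorname{dev}$ is injective.

It follows that $\Gamma$ acts properly discontinuously on an open subset of $X$, so it is discrete. Moreover $V^+$ embeds in $M=X/\Gamma$. Since $E$ is complete, it is closed in $M$, and $M=E\cup_SM^-$.

Apply Theorem 5.1 to the complete orbifold $M^-$ with $\psi\equiv1$. The capacity is now independent of $t$, so it vanishes. Thus there are compactly supported functions $u_j$ on $M^-$, equal to $1$ on $S$, whose energies tend to $0$. They converge to $1$ locally in $L^2$. Extend them to $E$ by a fixed cutoff.

As $M$ has infinite volume, the bottom of its spectrum is positive [Co1]. So the $u_j$ are bounded in $L^2$, and $M^-$ has finite volume by Fatou's lemma. $\square$

**Theorem 6.2.** *Every closed connected spherical manifold $N$ is Kleinian. Its holonomy group is geometrically finite, and all its cusps have maximal rank.*

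*Proof.* The charts of $N$ extend to a collar $N\times[0,1)$ modeled on $(G,\overline X)$. Let $\varrho$ be a smooth defining function of $N$ in this collar. In each chart, $-\log\varrho$ differs from $-\log(1-|x|^2)$ by a function smooth up to $\partial X$.

The hyperbolic gradient and Hessian of such a function tend to zero at $\partial X$. This is because isometries moving $0$ towards $\partial X$ converge smoothly to constants on compact subsets of $X$. So the level sets of $\varrho$ near $N$ are strictly convex, and $E=\{0<\varrho\le\varrho_0\}$ is a convex end for small $\varrho_0$.

By Theorem 6.1, $\Gamma$ is discrete and the developing map is injective on the holonomy cover of $E$. On the holonomy cover of $E\cup N$ it is a local homeomorphism to $\overline X$ near the boundary, so it is injective there too. Thus $N=\Omega_0/\Gamma$, where $\Gamma$ acts freely and properly on a connected open set $\Omega_0\subset\Omega(\Gamma)$.

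The set $E\cup N$ is a compact neighborhood of $N$ in $(X\cup\Omega(\Gamma))/\Gamma$. A point of $\Omega(\Gamma)/\Gamma$ outside $N$ would have a neighborhood of infinite volume disjoint from $E$. This contradicts Theorem 6.1, so $\Omega_0=\Omega(\Gamma)$.

The unit neighborhood of the convex core does not accumulate on $N$, so it has finite volume. The finite subgroups of $\Gamma$ have bounded order by Selberg's lemma. These two properties characterize geometrical finiteness [Bo]. A cusp of non-maximal rank would make $\Omega(\Gamma)/\Gamma$ noncompact. $\square$

*Proof of Corollary 6.3.* Let $K$ be the kernel of the holonomy of a spherical structure on $N$. The holonomy group $\Gamma$ is finitely generated and linear, hence residually finite. So $R\subset K$.

Let $N'\to N$ be a finite connected cover, with holonomy group $\Gamma'$. Then $\Omega(\Gamma')=\Omega(\Gamma)$. By Theorem 6.2, the cover is the projection $\Omega(\Gamma)/\Gamma'\to\Omega(\Gamma)/\Gamma$. Its degree is therefore $[\Gamma:\Gamma']$, which means that $K\subset\pi_1N'$. Hence $K=R$.

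A cusp group of maximal rank contains $\mathbb Z^2$, whereas a convex cocompact group does not. So the holonomy is convex cocompact exactly when $\pi_1N/R$ contains no $\mathbb Z^2$. This condition depends only on $N$. $\square$

*Proof of Corollary 6.4.* By Corollary 6.3, $\Gamma\cong\pi_1N$. So $\Gamma$ is torsion-free, and $S\to M=X/\Gamma$ is a homotopy equivalence. In particular, $S$ does not bound a compact region, and $M$ has a cusp.

The cusp group has cohomological dimension $kn-1=\dim N$. By Strebel's theorem [St], it has finite index in the Poincaré duality group $\Gamma$. Hence the limit set of $\Gamma$ is a single point. Its complement is the nilpotent Iwasawa subgroup of $G$, on which $\Gamma$ acts isometrically with quotient $N$. $\square$

*Remarks 6.5.*

(1) The proof shows where the other two geometries differ. Over $\mathbb R$ there is no overdetermined system to continue. Over $\mathbb C$ we have $\lambda=0$, so (5.1) is lost. The boundary of the envelope may then have real codimension two, as it does for the unwrapped circle bundles of §1.

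(2) By Corollary 6.3, the developing map is injective on the universal cover $\widetilde N$ exactly when $\pi_1N$ is residually finite. We do not prove that this is always so, or equivalently that $\Omega(\Gamma)$ is always simply connected.
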